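\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\tM}{\widetilde M}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qu}[thm]{Question}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\theoremstyle{definition}
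\newtheorem{de}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{Fixed points in CAT(0) polyhedra, expanders and warped cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a lattice in a simple Lie group with property (T) fixes a point whenever it acts on a CAT(0) Euclidean complex, with a Kazhdan constant that depends neither on the complex nor on its dimension. In particular, there are CAT($-1$) groups with no unbounded action on any such complex. We deduce that the finite quotients and the warped cones of these lattices expand with respect to all CAT(0) polyhedra at once, and that their irreducible representations over arbitrary fields are dimension expanders. The main step is a regularity theorem for harmonic maps into general CAT(0) polyhedra.
\end{abstract}

\section{Introduction}

This paper concerns spectral gaps with values in singular spaces of non-positive curvature. We extend the superrigidity theorem of Gromov and Schoen from Euclidean buildings to arbitrary CAT(0) Euclidean complexes.

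The estimate we obtain is uniform in the complex. It therefore passes to infinite products, and this gives new expansion properties for Margulis' expanders, for warped cones and for linear representations in positive characteristic.

\

{\bf Expanders and non-positive curvature.}
Let $\Gamma$ be a group with a finite symmetric generating set $S$, and let $X$ be a metric space. A measure preserving action on a probability space $\Gamma\curvearrowright(Y,\nu)$ has an \emph{$X$-valued spectral gap} with constant $\beta$ if
\begin{equation}\label{eq:gap}
 \iint d\big(f(y),f(y')\big)^2\,d\nu(y)\,d\nu(y')\leq\beta\sum_{s\in S}\int d\big(f(y),f(sy)\big)^2\,d\nu(y)
\end{equation}
for every measurable $f\colon Y\to X$ taking finitely many values. A sequence of finite Schreier graphs of growing size is a \emph{family of expanders with respect to $X$} if \eqref{eq:gap} holds for all of them with the same $\beta$. For $X=\RR$ this is the usual notion.

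Vigolo \cite{Vig19} proved that the level sets of Roe's warped cone \cite{Roe05} form a family of expanders exactly when the underlying action is expanding in measure. For measure preserving actions this is \eqref{eq:gap} with $X=\RR$. There are now graphs and warped cones which expand with respect to every uniformly convex Banach space \cite{Laf08,MN14,NS17,LV19,Saw20}.

Less is known for \emph{Hadamard spaces}, \emph{i.e.}\ complete CAT(0) spaces. Every family of expanders expands with respect to Hadamard manifolds, but singularities change the picture. Following Gromov \cite{Gro03}, Kondo \cite{Kon12} showed that expanders of logarithmic girth embed with bounded distortion into two-dimensional CAT(0) polyhedral cones. The basic problem is the following (see \cite{Gro03,MN15}):

\begin{qu}\label{qu:gromov}
Is there a family of expanders with respect to all Hadamard spaces?
\end{qu}

Since one can take products, such a family would satisfy \eqref{eq:gap} with one constant for all targets. The known estimates \cite{Wan00,IN05} depend on the singularities of the target. To our knowledge, no family was known to have a uniform constant even for Euclidean buildings of unbounded rank.

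\

{\bf Lattices acting on polyhedra.}
By a \emph{Euclidean complex} we mean a complete piecewise Euclidean polyhedral complex which is locally finite or has finitely many isometry types of cells.

Gromov and Schoen \cite{GS92} introduced harmonic maps into CAT(0) complexes. When the target is a Euclidean building, or more generally an $F$-connected complex, they proved that the singular set of a harmonic map has codimension two. This allowed them to apply the Bochner formula of Corlette \cite{Cor92} and to prove fixed point theorems for lattices. The method was extended to hyperbolic buildings and related complexes in \cite{DMV11,DM16}, and to non-discrete Euclidean buildings in \cite{BDM24}. In all these cases the target has a rich supply of apartments.

For general complexes, Farb \cite{Far09} obtained fixed point theorems from Helly's theorem and the structure of nilpotent subgroups. Real hyperbolic manifolds carry non-positively curved piecewise Euclidean metrics \cite{CDM97}, while irreducible locally symmetric manifolds of higher rank do not \cite{DOZ99}. These results leave open whether every hyperbolic group acts properly on a CAT(0) Euclidean complex.

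\

{\bf A uniform fixed point theorem and its consequences.}
From now on $G$ is a connected, non-compact, simple linear Lie group with property (T), that is, one not locally isomorphic to any $\SO(r,1)$ or $\SU(r,1)$. We fix a lattice $\Gamma<G$ and a finite symmetric generating set $S$. Our main result is:

\begin{alphthm}\label{thm:A}
There is a constant $\kappa=\kappa(\Gamma,S)$ with the following property. For every isometric action of $\Gamma$ on a CAT(0) Euclidean complex $X$ and every $x\in X$, there is a $\Gamma$-fixed point $z\in X$ with
\[
 d(x,z)\leq\kappa\max_{s\in S}d(x,sx).
\]
The same holds for every almost polyhedral Hadamard space.
\end{alphthm}

Almost polyhedral spaces are introduced in Definition \ref{de:poly}. They include Hilbert spaces and all $\ell^2$-products of CAT(0) Euclidean complexes. Some hypothesis on $X$ is necessary, because $\Gamma$ acts on its symmetric space.

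Cocompact lattices in $\Sp(r,1)$, $r\geq2$, act geometrically on CAT($-1$) manifolds. We thus obtain:

\begin{cor}
There are infinite hyperbolic groups, acting geometrically on CAT($-1$) spaces, which fix a point in every isometric action on a CAT(0) Euclidean complex. A closed quaternionic hyperbolic manifold of dimension at least $8$ is not homotopy equivalent to any finite Euclidean complex of non-positive curvature.
\end{cor}

The uniformity of $\kappa$ answers Question \ref{qu:gromov} for all targets with polyhedral singularities.

\begin{alphthm}\label{thm:B}
Let $X$ be a Hadamard space which is almost polyhedral, or all of whose tangent cones are. Then every ergodic measure preserving action of $\Gamma$ on a probability space has an $X$-valued spectral gap with constant $4\kappa^2$. In particular:
\begin{itemize}
\item[(i)] connected finite Schreier graphs of $\Gamma$ of growing size form a family of expanders with respect to all such $X$, with one constant;
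\item[(ii)] the warped cone of an ergodic volume preserving action of $\Gamma$ by homeomorphisms on a closed connected Riemannian manifold of positive dimension does not coarsely embed into any such $X$.
\end{itemize}
\end{alphthm}

The condition on tangent cones covers Hadamard manifolds, piecewise hyperbolic complexes with finitely many shapes, and non-discrete buildings. The theorem applies, for instance, to the Cayley graphs of $\SL_3(\ZZ/m\ZZ)$ and to the warped cone of $\SL_3(\ZZ)\curvearrowright\mathbb T^3$. We do not settle Question \ref{qu:gromov} for arbitrary Hadamard spaces.

A second consequence is a linear analogue of expansion in measure. Wigderson proposed to obtain \emph{dimension expanders} from irreducible representations of expanding groups (see \cite{DW10}). Lubotzky and Zelmanov \cite{LZ08} carried this out for unitary representations, leaving positive characteristic open. Explicit dimension expanders over all fields were later derived from the monotone expanders of Bourgain and Yehudayoff \cite{BY13}. For our lattices the original proposal works over every field.

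\begin{alphthm}\label{thm:C}
Let $V$ be a finite dimensional irreducible representation of $\Gamma$ over any field. Every subspace $U\subseteq V$ with $\dim U\leq\frac12\dim V$ satisfies
\[
 \dim\Big(U+\sum_{s\in S}sU\Big)\geq\Big(1+\frac1{8\kappa^2}\Big)\dim U.
\]
\end{alphthm}

The proof of Theorem \ref{thm:A} follows the strategy of \cite{GS92}, with a different treatment of the singular set. The Bochner inequality we need is linear in the pull-back metric $\pi_u$ of a harmonic map $u$, and it holds pointwise almost everywhere. Our main tool, Theorem \ref{thm:reg}, states that the distributional Laplacian of $\pi_u$ is a locally integrable function. We prove it by combining a monotonicity formula of Weiss type with Carleson's embedding theorem. The weak type $(1,1)$ estimate for singular integrals then turns the pointwise inequality into a distributional one. No bound on the dimension of the singular set is required.

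\

{\bf Organisation of the paper.}
Section \ref{sec:prelim} collects definitions and standard facts on harmonic maps. Section \ref{sec:bochner} gives the Bochner inequality for real valued functions. In Section \ref{sec:reg} we prove the regularity theorem, which we use in Section \ref{sec:weak} to extend that inequality to singular targets. Theorem \ref{thm:A} is proved in Section \ref{sec:fixed}, and Theorems \ref{thm:B} and \ref{thm:C} in Section \ref{sec:appl}.

\section{Notation and preliminary facts}\label{sec:prelim}

We refer to \cite{BH99} for CAT(0) geometry. All products carry the $\ell^2$ metric. In a Euclidean cone we write $0$ for the apex and $|z|=d(0,z)$. The law of cosines gives, for $t,t'>0$,
\begin{equation}\label{eq:cone}
 d(tz,t'z')^2=tt'\,d(z,z')^2+(t-t')\big(t|z|^2-t'|z'|^2\big).
\end{equation}
In a CAT(0) cone every geodesic lies in a flat sector or passes through the apex. Hence $|c(t)|^2-t^2$ is affine along each unit speed geodesic $c$. If $\iota$ is an isometric embedding of an open ball of $\RR^m$ into the cone, it follows that
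\begin{equation}\label{eq:flat}
 |\iota(y)|^2=\|y-y_0\|^2+c_0
\end{equation}
for some $y_0\in\RR^m$ and $c_0\in\RR$. Since $|\iota(\cdot)|$ is $1$-Lipschitz, $c_0\geq0$.

The next definition is modelled on the local characterisation of polyhedra in \cite{LP15}. A space is \emph{finite dimensional} if its compact subsets have bounded topological dimension.

\begin{de}\label{de:poly}
A Hadamard space $X$ is \emph{polyhedral} if every $z\in X$ has a neighbourhood isometric to a neighbourhood of the apex of a finite dimensional Euclidean cone, with $z$ corresponding to the apex. It is \emph{almost polyhedral} if, for every $\varepsilon>0$, every finite subset of $X$ lies within distance $\varepsilon$ of a closed convex subset which is polyhedral.
\end{de}

CAT(0) Euclidean complexes are polyhedral \cite[Theorem I.7.39]{BH99}. So are rescalings and finite products of polyhedral spaces.

Given a probability space $Y$, let $L^2(Y;X)$ be the completion of the set of finitely valued measurable maps $Y\to X$ for the distance $(\int d(f,f')^2)^{1/2}$. It is a Hadamard space. If $X'\subseteq X$ is closed and convex, the maps into $X'$ that are constant on the atoms of a finite partition form a closed convex subset, isometric to a product of rescaled copies of $X'$. Therefore $L^2(Y;X)$ is almost polyhedral whenever $X$ is.

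\

We use the theory of Korevaar and Schoen \cite[Sections 1--2]{KS93} for maps from a Riemannian domain $\Omega$ to a Hadamard space $X$. A map is \emph{harmonic} if it locally minimises the energy.
\begin{itemize}
\item[(H1)] A map $f\in W^{1,2}(\Omega,X)$ has a positive semidefinite \emph{pull-back tensor} $\pi_f\in L^1$. If $\zeta$ is a vector field with flow $\phi_t$, then $\pi_f(\zeta,\zeta)$ is the limit in $L^1_{\rm loc}$ of $t^{-2}d(f,f\circ\phi_t)^2$. The energy is $E(f)=\int e_f$, where $e_f=\tr\pi_f$. It is lower semicontinuous under $L^2$ convergence.
\item[(H2)] On a ball there is a unique map of least energy with the same trace as a given $W^{1,2}$ map. Harmonic maps are locally Lipschitz. Maps with equal traces on a common Lipschitz boundary can be glued, and their energies add.
\item[(H3)] If $u$ and $u'$ are harmonic, then $d(u,u')^2$ is weakly subharmonic.
\item[(H4)] A harmonic map is stationary for variations of the domain: for every compactly supported vector field $\zeta$,
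$\int\big(e_u\dv\zeta-2\langle\pi_u,\nabla\zeta\rangle\big)=0$ (see also \cite[Section 2]{GS92}).
\end{itemize}
Projections onto closed convex sets are $1$-Lipschitz. A map into such a set is therefore harmonic if and only if it is harmonic as a map into $X$.

\begin{lem}\label{lem:mid}
Let $f_0,f_1$ be $W^{1,2}$ maps on an $n$-dimensional ball and let $f_{1/2}$ be their pointwise midpoint. Put $\bar E=(E(f_0)+E(f_1))/2$. Then
\[
 \|\pi_{f_0}-\pi_{f_1}\|_{L^1}^2\leq C_n\,\bar E\,\big(\bar E-E(f_{1/2})\big).
\]
\end{lem}

\begin{proof}
Choose an orthonormal frame $(\zeta_i)$. Let $a_i$ and $b_i$ be the square roots of $\pi_{f_0}(\zeta_i,\zeta_i)$ and $\pi_{f_1}(\zeta_i,\zeta_i)$. By convexity of the metric,
\[
 e_{f_{1/2}}\leq\sum_i\Big(\frac{a_i+b_i}2\Big)^2=\frac{e_{f_0}+e_{f_1}}2-\frac14\sum_i(a_i-b_i)^2.
\]
The Cauchy--Schwarz inequality gives the required bound for $\int|a_i^2-b_i^2|$. For the off-diagonal entries use frames containing $(\zeta_i\pm\zeta_j)/\sqrt2$.
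\end{proof}

\section{A pointwise Bochner inequality}\label{sec:bochner}

Let $\fr g=\fr k\oplus\fr p$ be a Cartan decomposition of the Lie algebra of $G$, and let $\mathsf B$ be the Killing form. We use the inner products $\mathsf B$ on $\fr p$ and $-\mathsf B$ on $\fr k$. Let $\tM=G/K$ be the symmetric space and $n$ its dimension. Its curvature is $R(y,y')=-\operatorname{ad}[y,y']$, and $\Ric=-\frac12\mathsf B$.

The next result is a form of Matsushima's formula \cite{Mat62,KN62}; see also \cite{Cor92,MSY93}. We give the proof because we need the left hand side to be linear in $dv\otimes dv$.

\begin{prop}\label{prop:bochner}
There are a $G$-invariant, hence parallel, tensor $Q$ on $\tM$ and a constant $c>0$ such that the operator $\CD\pi\coloneqq\sum Q_{ijkl}\nabla_i\nabla_l\pi_{jk}$ satisfies
\[
 \CD(dv\otimes dv)\geq c\,|dv|^2
\]
for every real harmonic function $v$ on an open subset of $\tM$.
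\end{prop}

\begin{proof}
Let $\fr k_1$ be a semisimple ideal of $\fr k$ whose own Killing form equals $(1-a)\mathsf B|_{\fr k_1}$ for a constant $a$. Then $\tr_{\fr p}(LL')=a\,\mathsf B(L,L')$ for $L\in\fr k_1$ and $L'\in\fr k$. As $\fr p$ is irreducible under $\fr k$, each $\fr k_1$-constituent of $\fr p\otimes\mathbb C$ is a fixed module of highest weight $\lambda$, or its dual. If $(L^\alpha)$ is an orthonormal basis of $\fr k_1$, the Casimir operator $-\sum(L^\alpha)^2$ acts on $\fr p$ as the scalar
\[
 \langle\lambda,\lambda+2\varrho\rangle\eqqcolon b\,|\lambda|^2,
\]
where $\varrho$ is half the sum of the positive roots.

The table below runs through the classification \cite[Chapter X]{Hel78} of the simple algebras with property (T). In each case it gives a choice of $\fr k_1$ with $ab>1$. Here $h^\vee$ is the dual Coxeter number, and $\fr{su}(2)$ in the ninth row belongs to a long root.
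\begin{center}\small
\begin{tabular}{lllll}
$\fr g$&$\fr k_1$&module&$a$&$b$\\\hline
complex, not $\fr{sl}_2(\mathbb C)$&$\fr k$&adjoint&$1/2$&$h^\vee$\\
$\fr{sl}_r(\RR)$, $r\geq3$&$\fr{so}(r)$&$S^2_0$&$(r+2)/2r$&$r/2$\\
$\fr{sl}_r(\mathbb H)$, $r\geq3$&$\fr{sp}(r)$&$\Lambda^2_0$&$(r-1)/2r$&$2r$\\
$\fr{so}(p,q)$, $p\geq2$, $q\geq3$&$\fr{so}(q)$&standard&$p/(p+q-2)$&$q-1$\\
$\fr{su}(p,q)$, $p,q\geq2$&$\fr{su}(q)$&standard&$p/(p+q)$&$q+1$\\
$\fr{sp}(p,q)$, $p\geq2$, $q\geq1$&$\fr{sp}(q)$&standard&$p/(p+q+1)$&$2q+1$\\
$\fr{sp}_{2r}(\RR)$, $r\geq2$&$\fr{su}(r)$&$S^2$&$(r+2)/(2r+2)$&$(r+2)/2$\\
$\fr{so}^*(2r)$, $r\geq4$&$\fr{su}(r)$&$\Lambda^2$&$(r-2)/(2r-2)$&$r+1$\\
$\fr g_{2(2)},\fr f_{4(4)},\fr e_{6(2)},\fr e_{7(-5)},\fr e_{8(-24)}$&$\fr{su}(2)$&standard&$1-2/h^\vee$&$3$\\
$\fr f_{4(-20)}$&$\fr{so}(9)$&spin&$2/9$&$9$\\
$\fr e_{6(6)}$&$\fr{sp}(4)$&$\Lambda^4_0$&$7/12$&$6$\\
$\fr e_{6(-14)}$&$\fr{so}(10)$&half-spin&$1/3$&$9$\\
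$\fr e_{6(-26)}$&$\fr f_4$&$\mathbf{26}$&$1/4$&$12$\\
$\fr e_{7(7)}$&$\fr{su}(8)$&$\Lambda^4$&$5/9$&$9$\\
$\fr e_{7(-25)}$&$\fr e_6$&$\mathbf{27}$&$1/3$&$13$\\
$\fr e_{8(8)}$&$\fr{so}(16)$&half-spin&$8/15$&$15$
\end{tabular}
\end{center}

Fix an orthonormal basis $(y_i)$ of $\fr p$, write $L_{ij}=\langle y_i,Ly_j\rangle$, and set
\[
 Q_{ijkl}\coloneqq\sum_\alpha L^\alpha_{ij}L^\alpha_{kl}-|\lambda|^2(\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk}).
\]
This tensor is $K$-invariant. Let $h=\nabla dv$. Since $Q$ is skew in $k,l$ and $h$ is symmetric,
\begin{equation}\label{eq:split}
 \CD(dv\otimes dv)=\sum Q_{ijkl}\nabla_i(v_kh_{jl})=\sum Q_{ijkl}h_{ik}h_{jl}+\sum Q_{ijkl}v_k\nabla_i\nabla_jv_l.
\end{equation}

On $\fr p\otimes\fr p$ the Casimir operator equals $2b|\lambda|^2-2\sum L^\alpha\otimes L^\alpha$. On the tensor product of two constituents with highest weights $\lambda',\lambda''$, its largest eigenvalue is attained at $\lambda'+\lambda''$. That eigenvalue is $2b|\lambda|^2+2\langle\lambda',\lambda''\rangle$. Hence $\sum L^\alpha\otimes L^\alpha\geq-|\lambda|^2$. As $\tr h=0$, the first sum on the right of \eqref{eq:split} is
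\[
 \Big\langle h,\sum_\alpha(L^\alpha\otimes L^\alpha)h\Big\rangle+|\lambda|^2|h|^2\geq0.
\]

For $L\in\fr k_1$ and $L'\in\fr k$ we have $\mathsf B\big(\sum L_{ij}[y_i,y_j],L'\big)=\tr_{\fr p}(LL')$, so $\sum L_{ij}[y_i,y_j]=aL$. Thus
\[
 \sum L_{ij}\nabla_i\nabla_j\nabla v=\tfrac12\sum L_{ij}R(y_i,y_j)\nabla v=-\tfrac a2L\nabla v.
\]
The last sum in \eqref{eq:split} therefore equals
\[
 \tfrac12ab|\lambda|^2|dv|^2+|\lambda|^2\Ric(\nabla v,\nabla v)=\tfrac12(ab-1)|\lambda|^2|dv|^2.\qedhere
\]
\end{proof}

\section{Harmonic maps into polyhedral spaces}\label{sec:reg}

In this section $\Omega\subseteq\tM$ is open, $X$ is a polyhedral Hadamard space and $u\colon\Omega\to X$ is harmonic. Constants may depend on $u$ and $X$; none of them enters the constant of Theorem \ref{thm:A}.

\begin{de}
A point of $\Omega$ is \emph{regular} if near it $u=\iota\circ v$, where $v$ is a classical harmonic map into an open ball of some $\RR^m$ and $\iota$ is an isometric embedding of that ball into $X$. On the regular set we write $|h|=|\nabla dv|$.
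\end{de}

The regular set is open. There $\pi_u=\sum_adv^a\otimes dv^a$ is smooth, and the classical Bochner formula reads
\begin{equation}\label{eq:classical}
 \Delta e_u=2|h|^2+2\langle\Ric,\pi_u\rangle=2|h|^2-e_u.
\end{equation}

\begin{thm}\label{thm:reg}
Almost every point of $\Omega$ is regular. Moreover $\pi_u\in W^{1,2}_{\rm loc}$, and the distribution $\nabla^*\nabla\pi_u$ belongs to $L^1_{\rm loc}$.
\end{thm}

We first localise. For $z\in X$, let $m(z)<\infty$ be the largest $m$ such that the cone at $z$ splits as $\RR^m\times\CC$ for some cone $\CC$. Given $x_0\in\Omega$, put $m=m(u(x_0))$. On a small ball $B$ about $x_0$ we can regard $u$ as a Lipschitz harmonic map
\[
 u=(v,w)\colon B\to\RR^m\times\CC.
\]
Both $v$ and $w$ are harmonic. We take $B$ so small that it has a frame of Killing fields. Let $Z\coloneqq w^{-1}(0)$, and call $(B,Z)$ a \emph{chart}.

At a point of $\RR^m\times\CC$ outside $\RR^m\times\{0\}$, the tangent cone also splits off the radial line. So $Z$ contains every $x\in B$ with $m(u(x))=m$. Applying the Lindel\"of property for each value of $m$, we find that
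\begin{equation}\label{eq:cover}
 \text{$\Omega$ is covered by the sets $Z$ of countably many charts.}
\end{equation}

For a point $x$ we write $B_s=B_s(x)$, $\rho=d(x,\cdot)$ and $\xi=\rho\,\partial_\rho$. The field $\xi$ is smooth and $\nabla\xi=\mathrm{Id}+O(\rho^2)$. The following identities are those behind the frequency function of \cite{GS92}.

\begin{lem}\label{lem:ident}
Let $f$ be a Lipschitz harmonic map from a neighbourhood of $x$ into a complete CAT(0) cone. Then $\Delta|f|^2=2e_f$. Put
\[
 E(s)=\int_{B_s}e_f,\qquad I(s)=\int_{\partial B_s}|f|^2,\qquad J(s)=\int_{\partial B_s}\pi_f(\partial_\rho,\partial_\rho).
\]
For almost every small $s$ we have $2E=\int_{\partial B_s}\partial_\rho|f|^2$ and
\[
 I'=2E+\Big(\frac{n-1}s+O(s)\Big)I,\qquad E'=2J+\Big(\frac{n-2}s+O(s)\Big)E.
\]
\end{lem}

\begin{proof}
By \eqref{eq:cone} and (H1), $e_{\tau f}=\tau^2e_f+\langle\nabla\tau,\nabla(\tau|f|^2)\rangle$ for every positive smooth function $\tau$. Take $\tau=1+t\varphi$ with $\varphi$ of small support, and differentiate the energy at $t=0$. This gives $\Delta|f|^2=2e_f$.

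The formula for $E$ follows from the divergence theorem, and the one for $I'$ by differentiating in polar coordinates. For $E'$, apply (H4) to $\eta(\rho)\xi$ and let $\eta$ tend to the indicator function of $[0,s]$. One obtains $(n-2+O(s^2))E=s(E'-2J)$.
\end{proof}

\begin{lem}\label{lem:ae}
Almost every point of $\Omega$ is regular.
\end{lem}

\begin{proof}
By \eqref{eq:cover} it suffices to show that, in a chart, $w$ vanishes near every density point $x\in Z$. Since $|w|^2$ is subharmonic,
\[
 \sup_{B_s}|w|^2\leq C\,\frac{\vol(B_{2s}\smallsetminus Z)}{\vol(B_{2s})}\,\sup_{B_{2s}}|w|^2.
\]
So $|w|$ vanishes to infinite order at $x$.

Suppose that $w$ does not vanish near $x$, and apply Lemma \ref{lem:ident} to it. Then $E$ and $I$ are positive for small $s$, and $E^2\leq IJ$ by Cauchy--Schwarz. Hence
\[
 \Big(\log\frac{sE}I\Big)'=\frac{2J}E-\frac{2E}I+O(s)\geq-Cs.
\]
It follows that $sE/I$ stays bounded as $s\to0$. Then $I'/I\leq C/s$, so $I(s)$ is bounded below by a multiple of a power of $s$. This is a contradiction.
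\end{proof}

We now fix a chart $(B,Z)$ with a frame of Killing fields $\zeta_1,\dots,\zeta_n$. We write $\pi_{ij}=\pi_u(\zeta_i,\zeta_j)$ and $F=(1+|h|^2)^{1/2}$; the latter is defined almost everywhere.

\begin{lem}\label{lem:measure}
The functions $\pi_{ij}$ lie in $W^{1,2}_{\rm loc}(B)$ and the distributions $\Delta\pi_{ij}$ are Radon measures. For some constant $C_0$, the distribution
\[
 \mu\coloneqq\Delta e_u+C_0\vol
\]
is a Radon measure with $\mu\geq F^2\vol$. If $\mu$ is absolutely continuous, then so are all the $\Delta\pi_{ij}$.
\end{lem}

\begin{proof}
If $\zeta$ is a Killing field with flow $\phi_t$, then $u\circ\phi_t$ is harmonic. By (H1) and (H3), the bounded function $\pi_u(\zeta,\zeta)$ is weakly subharmonic. In particular it lies in $W^{1,2}_{\rm loc}$. Applying this to all linear combinations of the $\zeta_i$, we see that $(\Delta\pi_{ij})$ is a positive semidefinite matrix of measures.

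We have $e_u=\sum a^{ij}\pi_{ij}$, with $(a^{ij})$ smooth and positive definite. So $\Delta e_u$ differs from $\sum a^{ij}\Delta\pi_{ij}$ by a function in $L^2_{\rm loc}$. Its singular part is therefore non-negative, and locally it dominates the total variation of the singular part of each $\Delta\pi_{ij}$ up to a constant. By Lemma \ref{lem:ae}, its absolutely continuous part is given by \eqref{eq:classical}.
\end{proof}

In particular $F\in L^2_{\rm loc}(B)$. Let $\theta\coloneqq2n/(n+2)$ and
\[
 H(x,t)\coloneqq\Big(\frac1{\vol B_t(x)}\int_{B_t(x)}F^\theta\Big)^{1/\theta}.
\]
The next lemma bounds the whole of $\mu$, singular part included, in terms of the classical Hessian. It will be essential that $\theta<2$.

\begin{lem}\label{lem:weiss}
Let $A\subseteq Z$ be compact. There is a constant $C$ such that, for all $x\in A$ and all sufficiently small $s$,
\[
 s^{2-n}\mu\big(B_s(x)\big)\leq C\int_0^{8s}H(x,t)^2\,t\,dt.
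\]
\end{lem}

\begin{proof}
Since $u(x)\in\RR^m\times\{0\}$, after a translation we may take $u(x)$ to be the apex of the cone $\RR^m\times\CC$. We apply Lemma \ref{lem:ident} to $u$ itself. As $u$ is Lipschitz, $E=O(s^n)$ and $I=O(s^{n+1})$. These and all the estimates below are uniform in $x\in A$. Following Weiss \cite{Wei99}, consider
\[
 W(s)\coloneqq s^{-n}E(s)-s^{-n-1}I(s).
\]

\emph{Step 1: a lower bound for $W$.}
Put $P(t)=t^{-n}E(t)$. We have $(s^{1-n}I)'=2sP+O(s^3)$, whence
\begin{equation}\label{eq:WP}
 W(s)=P(s)-\frac2{s^2}\int_0^stP(t)\,dt+O(s^2)=\frac1{s^2}\int_0^st^2P'(t)\,dt+O(s^2).
\end{equation}
Since $e_u\in W^{1,2}_{\rm loc}$, for almost every $t$ we have
\[
 \int_{B_t}\frac{t^2-\rho^2}2\,d(\Delta e_u)=\int_{B_t}\xi(e_u)=tE'(t)-nE(t)+O(t^{n+2}).
\]
As $tE'-nE=t^{n+1}P'$, this gives $P'(t)\geq\frac38t^{1-n}\mu(B_{t/2})-Ct$. In particular the bounded function $P$ has a limit at $0$. From \eqref{eq:WP} we obtain $W(0^+)=0$ and
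\begin{equation}\label{eq:lower}
 s^{2-n}\mu(B_{s/4})\leq C\,W(s)+Cs^2.
\end{equation}

\emph{Step 2: the derivative of $W$.}
Set
\[
 \Psi\coloneqq|u|^2-\xi\big(|u|^2\big)+\pi_u(\xi,\xi).
\]
Lemma \ref{lem:ident} gives
\[
 W'(s)=2s^{-n-2}\big(I-2sE+s^2J\big)+O(s)=2s^{-n-2}\int_{\partial B_s}\Psi+O(s).
\]
For a general CAT(0) target one would only get a lower bound here; equality holds because the target is a cone. Since $W(0^+)=0$,
\begin{equation}\label{eq:upper}
 W(s)\leq2\int_{B_s}\Psi\,\rho^{-n-2}+Cs^2.
\end{equation}

\emph{Step 3: an estimate for $\Psi$.}
The function $|u|^2$ has bounded Laplacian, so it lies in $W^{2,2}_{\rm loc}$. With Lemma \ref{lem:measure} this shows that $\Psi\in W^{1,2}_{\rm loc}$.

Near a regular point write $u=\iota\circ\tilde v$. By \eqref{eq:flat},
\[
 \Psi=\|\tilde v-y_0-d\tilde v(\xi)\|^2+c_0,\qquad c_0\geq0.
\]
The differential of $\tilde v-d\tilde v(\xi)$ is $d\tilde v\circ(\mathrm{Id}-\nabla\xi)-\nabla d\tilde v(\cdot,\xi)$, whose norm is at most $C\rho F$. By Lemma \ref{lem:ae}, almost everywhere we therefore have $\Psi\geq0$ and $|\nabla\sqrt{\Psi+\varepsilon}|\leq C\rho F$, for every $\varepsilon>0$. Let $\varepsilon\to0$. The function $\psi\coloneqq\sqrt\Psi$ then lies in $W^{1,2}_{\rm loc}$ and satisfies
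\[
 |\nabla\psi|\leq C\rho F,\qquad0\leq\psi\leq C\rho.
\]

Let $\psi_t$ be the mean of $\psi$ on $B_t$, and let $N(t)$ be its quadratic mean. By the Sobolev--Poincar\'e inequality with exponents $\theta$ and $2$, the quadratic mean of $\psi-\psi_t$ on $B_t$ is at most $Ct^2H(x,t)$. The same bound follows for $|\psi_t-\psi_{t/2}|$. As $\psi_t\to0$ when $t\to0$, we get
\[
 N(t)\leq C\sum_{j\geq0}(2^{-j}t)^2H(x,2^{-j}t).
\]
Fubini's theorem and Minkowski's inequality now yield
\begin{align*}
 \Big(\int_{B_s}\Psi\rho^{-n-2}\Big)^{1/2}&\leq C\Big(\int_0^{2s}N(t)^2\,\frac{dt}{t^3}\Big)^{1/2}\\
 &\leq C\sum_{j\geq0}2^{-j}\Big(\int_0^{2s}H(x,t)^2\,t\,dt\Big)^{1/2}.
\end{align*}
Combine this with \eqref{eq:lower} and \eqref{eq:upper}, and replace $s$ by $4s$. The terms $Cs^2$ are absorbed because $H\geq1$.
\end{proof}

We will use Carleson's embedding theorem \cite[Chapter II, \S2]{Ste93} in the following form. Suppose that a measure $\Sigma$ on pairs $(x,t)$ satisfies $\Sigma\big(B_r(y)\times(0,r)\big)\leq C_1r^n$ for all $y$ and $r$. Then $\int H^2\,d\Sigma\leq CC_1\int(H^*)^2$, where $H^*(y)=\sup\{H(x,t)\mid d(x,y)<t\}$. In our case $(H^*)^\theta$ is bounded by a multiple of the Hardy--Littlewood maximal function of $F^\theta$. Since $2/\theta>1$, the maximal theorem gives
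\begin{equation}\label{eq:carleson}
 \int H^2\,d\Sigma\leq CC_1\int F^2.
\end{equation}
The last integral may be restricted to the union of the balls $B_t(x)$ with $(x,t)$ in the support of $\Sigma$.

\begin{proof}[Proof of Theorem \ref{thm:reg}]
By \eqref{eq:cover} and Lemmas \ref{lem:ae} and \ref{lem:measure}, it remains to prove that in every chart $\mu(A)=0$ for each compact set $A\subseteq Z$ of volume zero.

Fix a small $s>0$. For $x\in A$ let
\[
 T(x)\coloneqq\sup_{0<t\leq s}t^{2-n}\mu\big(B_t(x)\big).
\]
This function is positive, and $T(x)\leq C\int_0^{8s}H(x,t)^2\,t\,dt$ by Lemma \ref{lem:weiss}.

Define the measure $\sigma\coloneqq T^{-1}\mu|_A$. If $r\leq s/2$ and $x\in A\cap B_r(y)$, then $T(x)\geq(2r)^{2-n}\mu(B_r(y))$. Hence
\[
 \sigma\big(B_r(y)\big)\leq(2r)^{n-2}\qquad\text{for }r\leq s/2.
\]
Covering the bounded set $A\cap B_r(y)$ by balls of radius $s/2$ gives $\sigma(B_r(y))\leq Cr^ns^{-2}$ for $r\geq s/2$. So the measure $d\Sigma=t\,dt\,d\sigma(x)$ on $A\times(0,8s)$ satisfies Carleson's condition with a constant independent of $s$. By \eqref{eq:carleson},
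\[
 \mu(A)=\int T\,d\sigma\leq C\int H^2\,d\Sigma\leq C\int_{\{d(\cdot,A)\leq8s\}}F^2.
\]
Since $F\in L^2_{\rm loc}$ and $\vol(A)=0$, the right hand side tends to $0$ with $s$.
\end{proof}

\section{The Bochner inequality for singular targets}\label{sec:weak}

Let $\CD^*$ be the formal adjoint of the operator of Proposition \ref{prop:bochner}. As $Q$ is parallel, $\CD^*1=0$.

\begin{prop}\label{prop:weak}
Let $X$ be an almost polyhedral Hadamard space and let $u\colon\Omega\to X$ be harmonic. For every non-negative $\varphi\in C_c^\infty(\Omega)$,
\begin{equation}\label{eq:weak}
 c\int\varphi\,e_u\leq\int\langle\pi_u,\CD^*\varphi\rangle.
\end{equation}
\end{prop}

The first part of the proof adapts a classical device for commuting convolutions with singular integrals of $L^1$ functions (see \cite{CC84}).

\begin{proof}
The statement is local, so we work on concentric balls $B''\Subset B'\Subset\Omega$.

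Assume first that $X$ is polyhedral. For a tensor field $\tau$ let
\[
 \|\tau\|\coloneqq\|\tau\|_{W^{1,1}(B')}+\|\nabla^*\nabla\tau\|_{L^1(B')}.
\]
Pseudodifferential operators of order zero are of weak type $(1,1)$ \cite[Chapters I and VI]{Ste93}. Using a cut-off function and a parametrix for $\nabla^*\nabla$, we obtain for smooth $\tau$
\begin{equation}\label{eq:CZ}
 \vol\big\{x\in B''\ \big|\ |\nabla^2\tau(x)|>\varepsilon\big\}\leq C\|\tau\|/\varepsilon.
\end{equation}

Call a tensor field on $\Omega$ \emph{tame} if it lies in $W^{1,1}_{\rm loc}$, its rough Laplacian lies in $L^1_{\rm loc}$, and it is smooth on an open set of full measure. We use the same word for fields defined only near $\overline{B'}$. If $\tau$ is tame, then $g\mapsto g^*\tau$ is continuous for $\|\cdot\|$ near $1\in G$, because isometries commute with $\nabla$.

Given a smooth probability density $\chi$ on $G$ supported near $1$, the field $\tau_\chi\coloneqq\int g^*\tau\,\chi(g)\,dg$ is smooth. As the support of $\chi$ shrinks, $\tau_\chi\to\tau$ for $\|\cdot\|$, and also locally in $C^2$ on the set where $\tau$ is smooth. By Fatou's lemma, \eqref{eq:CZ} therefore holds for every tame $\tau$, with $\nabla^2\tau$ understood pointwise.

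By Theorem \ref{thm:reg}, $\pi=\pi_u$ is tame. By Proposition \ref{prop:bochner} it satisfies $\CD\pi\geq c\tr\pi$ at every regular point. Now fix $\chi$. The integral defining $\pi_\chi$ is the limit, for $\|\cdot\|$, of Riemann sums $\tau_k$. These are finite convex combinations of translates of $\pi$. Each $\tau_k$ is thus tame and satisfies $\CD\tau_k\geq c\tr\tau_k$ pointwise almost everywhere.

Applying \eqref{eq:CZ} to $\tau_k-\pi_\chi$ shows that $\CD\tau_k\to\CD\pi_\chi$ in measure on $B''$. Hence $\CD\pi_\chi\geq c\tr\pi_\chi$ on $B''$. Since $\pi_\chi$ is smooth, we may multiply by $\varphi\in C_c^\infty(B'')$, $\varphi\geq0$, and integrate by parts. Shrinking the support of $\chi$ gives \eqref{eq:weak}.

\

Now let $X$ be almost polyhedral. The set $u(\overline{B'})$ is compact, so it lies within distance $\varepsilon$ of a closed convex polyhedral subset $X_\varepsilon$. Let $u_\varepsilon\colon B'\to X_\varepsilon$ be the energy minimiser whose trace is the projection of the trace of $u$. On $B'$ we have $E(u_\varepsilon)\leq E(u)$. We also have $d(u,u_\varepsilon)\leq\varepsilon$, by (H3) and the maximum principle.

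The midpoints of $u$ and $u_\varepsilon$ converge uniformly to $u$ as $\varepsilon\to0$, so the lower limit of their energies is at least $E(u)$. Lemma \ref{lem:mid} then shows that $\pi_{u_\varepsilon}\to\pi_u$ in $L^1(B')$. Thus \eqref{eq:weak} passes from $u_\varepsilon$ to $u$.
\end{proof}

\section{The fixed point theorem}\label{sec:fixed}

In this section all constants are independent of the target and of the action. We produce a fixed point by successive harmonic replacements on balls, as in the alternating method of Schwarz.

\begin{prop}\label{prop:cocompact}
Theorem \ref{thm:A} holds for every torsion-free cocompact lattice $\Lambda<G$.
\end{prop}

\begin{proof}
Cover the closed manifold $M=\Lambda\backslash\tM$ by balls $B_1,\dots,B_k$ of radius smaller than its injectivity radius. Choose a smooth partition of unity $(\varphi_j)$ with $\varphi_j$ compactly supported in $B_j$.

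Let $\Lambda$ act on an almost polyhedral space $X$. Let $f\colon\tM\to X$ be equivariant, with finite energy $E=\int_Me_f$. Define $f_j$ by replacing $f$, on every lift of $B_j$, with the energy minimiser having the same trace. Put $D_j=E-E(f_j)\geq0$.

The midpoint of $f$ and $f_j$ has the same trace on $\partial B_j$, so its energy is at least that of $f_j$. By Lemma \ref{lem:mid}, $\|\pi_f-\pi_{f_j}\|_{L^1}\leq C\sqrt{ED_j}$. Applying Proposition \ref{prop:weak} to $f_j$ on $B_j$, we get
\[
 c\int_M\varphi_je_f\leq\int_M\langle\pi_f,\CD^*\varphi_j\rangle+C\sqrt{ED_j}.
\]
Sum over $j$. Since $\sum_j\CD^*\varphi_j=0$, we find $cE\leq C\sum_j\sqrt{ED_j}$. So there is an index $j$ with
\begin{equation}\label{eq:decay}
 E(f_j)\leq(1-\eta)E(f),
\end{equation}
where $\eta\in(0,1)$ depends only on $M$ and the chosen cover. The function $d(f,f_j)$ lies in $W^{1,2}_0(B_j)$, with gradient at most $e_f^{1/2}+e_{f_j}^{1/2}$. The Poincar\'e inequality gives
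\begin{equation}\label{eq:move}
 \|d(f,f_j)\|_{L^2(M)}\leq C\sqrt{E(f)}.
\end{equation}

Now let $x\in X$, and let $\delta$ be its largest displacement under the generators of $\Lambda$. Choose $\omega\in C_c^\infty(\tM)$ with $\omega\geq0$ and $\sum_{\gamma\in\Lambda}\omega(\gamma^{-1}y)=1$ for all $y$. Let $f^{(0)}(y)$ be the barycentre of the points $\gamma x$ with weights $\omega(\gamma^{-1}y)$. Barycentres are $1$-Lipschitz for the $L^1$-Wasserstein distance \cite{Stu03}. So $f^{(0)}$ is equivariant and $C\delta$-Lipschitz, and it stays within $C\delta$ of $x$ on a fixed bounded fundamental domain.

Iterating \eqref{eq:decay} gives equivariant maps $f^{(i)}$ with $E(f^{(i)})\leq C(1-\eta)^i\delta^2$. By \eqref{eq:move} they converge in $L^2$ to an equivariant map at distance at most $C\delta$ from $f^{(0)}$. The limit has zero energy, so it is constant. Its value $z$ is fixed by $\Lambda$, and $d(x,z)\leq C\delta$.
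\end{proof}

We pass to general lattices by the usual induction argument. Let $Y\subset G$ be a Borel fundamental domain for the right action of $\Gamma$, with Haar measure normalised so that $Y$ has measure $1$. For $g\in G$ and $y\in Y$, define $\alpha(g,y)\in\Gamma$ by $g^{-1}y\in Y\alpha(g,y)$, and put
\[
 \ell(g)\coloneqq\Big(\int_Y|\alpha(g,y)|_S^2\,dy\Big)^{1/2}.
\]
One can choose $Y$ so that $\ell$ is finite on $G$. This is clear if $\Gamma$ is cocompact. Otherwise it is a theorem of Shalom: see \cite[Section 2]{Sha00a} for higher rank, and \cite[Section 3]{Sha00b} for $\Sp(r,1)$ and $F_{4(-20)}$. Being measurable and subadditive, $\ell$ is then bounded on compact sets.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\delta=\max_{s\in S}d(x,sx)$. Identify $\widehat X=L^2(Y;X)$ with a space of maps $f\colon G\to X$ satisfying $f(y\gamma)=\gamma^{-1}f(y)$. It is almost polyhedral, and $G$ acts on it isometrically by left translations. The element $\hat x$ which equals $x$ on $Y$ satisfies $d(\hat x,g\hat x)\leq\ell(g)\delta$.

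By \cite{Bor63}, $G$ contains a torsion-free cocompact lattice $\Lambda$. By Proposition \ref{prop:cocompact}, the $\Lambda$-orbit of $\hat x$ has diameter at most $C\delta$. As $G$ is the product of $\Lambda$ and a compact set, the same holds for the $G$-orbit, with a larger constant.

The circumcentre of this orbit is $G$-fixed and lies within $C\delta$ of $\hat x$. By Fubini's theorem it is almost everywhere equal to a constant $z\in X$. Then $z$ is $\Gamma$-fixed and $d(x,z)\leq C\delta$.
\end{proof}

\section{Expanders, warped cones and dimension expanders}\label{sec:appl}

{\bf Spectral gaps.}
We first prove the inequality of Theorem \ref{thm:B}. Let $\Gamma\curvearrowright(Y,\nu)$ be ergodic and let $f\colon Y\to X$ take finitely many values.

Suppose that $X$ is almost polyhedral. The group $\Gamma$ acts on $L^2(Y;X)$ by precomposition, and by ergodicity its fixed points are the constant maps. Theorem \ref{thm:A} gives
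\begin{equation}\label{eq:var}
 \inf_{z\in X}\int d(f,z)^2\,d\nu\leq\kappa^2\sum_{s\in S}\int d\big(f(y),f(sy)\big)^2\,d\nu(y).
\end{equation}
By the triangle inequality, \eqref{eq:gap} holds with $\beta=4\kappa^2$.

Suppose instead that the completed tangent cones of $X$ are almost polyhedral. We argue as in \cite{Wan00,IN05}. Let $z$ be the barycentre of $f$. The logarithm map $\log_z\colon X\to T_zX$ is $1$-Lipschitz and preserves distances from $z$. By the first variation formula, the apex is the barycentre of $\log_z\circ f$. So \eqref{eq:var} for $\log_z\circ f$ implies \eqref{eq:var} for $f$.

Taking $Y$ finite proves part (i) of Theorem \ref{thm:B}.

\

{\bf Warped cones.}
Let $\Gamma$ act on a closed Riemannian manifold $(Y,\mathsf g)$ as in part (ii), and let $\nu$ be the normalised volume. The warped cone is $Y\times[1,\infty)$ with the largest metric $\delta_\Gamma$ that is bounded by the distance of $t^2\mathsf g+dt^2$ and satisfies $\delta_\Gamma((y,t),(sy,t))\leq1$ for $s\in S$. The following argument is that of \cite{NS17}.

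Suppose that $\Phi$ is a coarse embedding of the warped cone into $X$. For each $t$, partition $Y$ into finitely many Borel sets of diameter at most $1/t$ and choose a point in each. Let $f_t(y)=\Phi(\hat y,t)$, where $\hat y$ is the point chosen in the set containing $y$. The right hand side of \eqref{eq:gap} for $f_t$ is bounded independently of $t$.

On the other hand, $\delta_\Gamma((y,t),(y',t))\to\infty$ whenever $y'\notin\Gamma y$. Indeed, a chain of bounded length between these two points consists of boundedly many jumps by generators, together with paths whose projections to $Y$ have length $O(1/t)$. If such chains existed for arbitrarily large $t$, compactness would give $y'\in\Gamma y$.

Orbits are null sets, so by Fatou's lemma the left hand side of \eqref{eq:gap} for $f_t$ tends to infinity. This contradiction completes the proof of Theorem \ref{thm:B}.

\

{\bf Almost invariant subspaces.}
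For subspaces $U,U'$ of a finite dimensional vector space $V$, let
\[
 d_{\rm rk}(U,U')\coloneqq\dim(U+U')-\dim(U\cap U').
\]

\begin{thm}\label{thm:rank}
Let $V$ be a finite dimensional representation of $\Gamma$ over any field. For every subspace $U\subseteq V$ there is a $\Gamma$-invariant subspace $U'$ with
\[
 d_{\rm rk}(U,U')\leq4\kappa^2\max_{s\in S}d_{\rm rk}(U,sU).
\]
\end{thm}

\begin{proof}
Let $X$ be the set of weighted flags of $V$, \emph{i.e.}\ flags $0\subsetneq V_1\subsetneq\dots\subsetneq V_k=V$ with real weights $t_1>\dots>t_k$. Any two flags have a common adapted basis. Giving each basis vector in $V_i\smallsetminus V_{i-1}$ the weight $t_i$, we obtain two vectors of $\RR^{\dim V}$, and we declare their Euclidean distance to be the distance of the two weighted flags.

With this metric, $X$ is the product of $\RR$ and the Euclidean cone over the spherical building of $V$. It is therefore a polyhedral Hadamard space \cite[Chapter II.10, Appendix]{BH99}, and $\Gamma$ acts on it by isometries. Let $x_U$ be the point with weight $1$ on $U$ and $0$ on $V/U$. Then $d(x_U,x_{U'})^2=d_{\rm rk}(U,U')$.

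Theorem \ref{thm:A} gives a fixed point $z$ with $d(x_U,z)^2\leq\kappa^2\max_sd_{\rm rk}(U,sU)$. Let $U'$ be the largest member of the flag of $z$ with weight at least $1/2$, or $0$ if there is none. It is invariant. In a basis adapted to $x_U$ and $z$, each vector lying in exactly one of $U$ and $U'$ contributes at least $1/4$ to $d(x_U,z)^2$. Hence $d_{\rm rk}(U,U')\leq4d(x_U,z)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By irreducibility, the subspace $U'$ of Theorem \ref{thm:rank} is $0$ or $V$. In both cases $d_{\rm rk}(U,U')\geq\dim U$. It remains to note that $d_{\rm rk}(U,sU)=2\big(\dim(U+sU)-\dim U\big)$.
\end{proof}

For example, the elementary matrices $1\pm E_{ij}$ act as dimension expanders, with one constant, on every irreducible representation of every group $\SL_3(\ZZ/m\ZZ)$ over every field.

\begin{rmk}
Property (T) alone implies none of Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}. The Kazhdan group $\SL_3(\FF_p[t])$ acts without fixed points on a Euclidean building. If $P$ is an irreducible polynomial of degree $2k$, this group acts on the $\FF_p$-vector space $(\FF_p[t]/P)^3$ transitively on non-zero vectors. The subspace $U$ of vectors with entries of degree less than $k$ has half the dimension, and $d_{\rm rk}(U,sU)$ is bounded independently of $k$. So Theorem \ref{thm:C} fails. By transitivity, two random translates of $U$ have an intersection of bounded expected dimension, so the maps $g\mapsto x_{g^{-1}U}$ on the finite quotients rule out a uniform constant in \eqref{eq:gap}.
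\end{rmk}

\begin{thebibliography}{MSY93}\small

\bibitem[BDM24]{BDM24} C.~Breiner, B.~Dees and C.~Mese, \emph{Harmonic maps into Euclidean buildings and non-Archimedean superrigidity}, preprint (2024).

\bibitem[BH99]{BH99} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Bor63]{Bor63} A.~Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology \textbf{2} (1963).

\bibitem[BY13]{BY13} J.~Bourgain and A.~Yehudayoff, \emph{Expansion in $\SL_2(\RR)$ and monotone expanders}, Geom. Funct. Anal. \textbf{23} (2013).

\bibitem[CC84]{CC84} A.~P.~Calder\'on and O.~N.~Capri, \emph{On the convergence in $L^1$ of singular integrals}, Studia Math. \textbf{78} (1984).

\bibitem[CDM97]{CDM97} R.~Charney, M.~Davis and G.~Moussong, \emph{Nonpositively curved, piecewise Euclidean structures on hyperbolic manifolds}, Michigan Math. J. \textbf{44} (1997).

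\bibitem[Cor92]{Cor92} K.~Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. \textbf{135} (1992).

\bibitem[DM16]{DM16} G.~Daskalopoulos and C.~Mese, \emph{On the singular set of harmonic maps into DM-complexes}, Mem. Amer. Math. Soc. \textbf{239} (2016).

\bibitem[DMV11]{DMV11} G.~Daskalopoulos, C.~Mese and A.~Vdovina, \emph{Superrigidity of hyperbolic buildings}, Geom. Funct. Anal. \textbf{21} (2011).

\bibitem[DOZ99]{DOZ99} M.~Davis, B.~Okun and F.~Zheng, \emph{Piecewise Euclidean structures and Eberlein's rigidity theorem in the singular case}, Geom. Topol. \textbf{3} (1999).

\bibitem[DW10]{DW10} Z.~Dvir and A.~Wigderson, \emph{Monotone expanders: constructions and applications}, Theory Comput. \textbf{6} (2010).

\bibitem[Far09]{Far09} B.~Farb, \emph{Group actions and Helly's theorem}, Adv. Math. \textbf{222} (2009).

\bibitem[Gro03]{Gro03} M.~Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. \textbf{13} (2003).

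\bibitem[GS92]{GS92} M.~Gromov and R.~Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES \textbf{76} (1992).

\bibitem[Hel78]{Hel78} S.~Helgason, \emph{Differential geometry, Lie groups, and symmetric spaces}, Academic Press, 1978.

\bibitem[IN05]{IN05} H.~Izeki and S.~Nayatani, \emph{Combinatorial harmonic maps and discrete-group actions on Hadamard spaces}, Geom. Dedicata \textbf{114} (2005).

\bibitem[KN62]{KN62} S.~Kaneyuki and T.~Nagano, \emph{On certain quadratic forms related to symmetric Riemannian spaces}, Osaka Math. J. \textbf{14} (1962).

\bibitem[Kon12]{Kon12} T.~Kondo, \emph{CAT(0) spaces and expanders}, Math. Z. \textbf{271} (2012).

\bibitem[KS93]{KS93} N.~Korevaar and R.~Schoen, \emph{Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. \textbf{1} (1993).

\bibitem[Laf08]{Laf08} V.~Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. \textbf{143} (2008).

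\bibitem[LP15]{LP15} N.~Lebedeva and A.~Petrunin, \emph{Local characterization of polyhedral spaces}, Geom. Dedicata \textbf{179} (2015).

\bibitem[LV19]{LV19} T.~de~Laat and F.~Vigolo, \emph{Superexpanders from group actions on compact manifolds}, Geom. Dedicata \textbf{200} (2019).

\bibitem[LZ08]{LZ08} A.~Lubotzky and E.~Zelmanov, \emph{Dimension expanders}, J. Algebra \textbf{319} (2008).

\bibitem[Mat62]{Mat62} Y.~Matsushima, \emph{On the first Betti number of compact quotient spaces of higher-dimensional symmetric spaces}, Ann. of Math. \textbf{75} (1962).

\bibitem[MN14]{MN14} M.~Mendel and A.~Naor, \emph{Nonlinear spectral calculus and super-expanders}, Publ. Math. IH\'ES \textbf{119} (2014).

\bibitem[MN15]{MN15} M.~Mendel and A.~Naor, \emph{Expanders with respect to Hadamard spaces and random graphs}, Duke Math. J. \textbf{164} (2015).

\bibitem[MSY93]{MSY93} N.~Mok, Y.-T.~Siu and S.-K.~Yeung, \emph{Geometric superrigidity}, Invent. Math. \textbf{113} (1993).

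\bibitem[NS17]{NS17} P.~Nowak and D.~Sawicki, \emph{Warped cones and spectral gaps}, Proc. Amer. Math. Soc. \textbf{145} (2017).

\bibitem[Roe05]{Roe05} J.~Roe, \emph{Warped cones and property A}, Geom. Topol. \textbf{9} (2005).

\bibitem[Saw20]{Saw20} D.~Sawicki, \em
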